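\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theorema}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Diagonal cubic surfaces]{Counting diagonal cubic surfaces with a Brauer--Manin obstruction}
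\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of diagonal cubic surfaces over $\Q$ of height at most $B$ with a Brauer--Manin obstruction to the Hasse principle is shown to be asymptotic to $cB^2(\log B)^{-2/3}$. On the algebraic side, we build a generator of the Brauer group from a Heisenberg extension of $\Q(\sqrt{-3})$, which expresses the obstruction through Frobenius elements. Cubic character sums and a large sieve for Artin representations then give the count.
\end{abstract}

\maketitle

\section{Introduction}
A basic question about a family of varieties over $\Q$ is how often its members have points over every completion but no rational point. One of the oldest test cases is the family of diagonal cubic surfaces
\[
X_a:\ a_0x_0^3+a_1x_1^3+a_2x_2^3+a_3x_3^3=0,\qquad a_0a_1a_2a_3\neq0.
\]
Cassels and Guy \cite{CG} showed that the Hasse principle fails for $a=(5,9,10,12)$.

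We call $a$ \emph{obstructed} if $X_a$ has an adelic point, but no adelic point orthogonal to $\Br X_a$ under Manin's pairing. An obstructed surface violates the Hasse principle, and a conjecture of Colliot-Th\'el\`ene and Sansuc predicts the converse. The height of $a\in\mathbb P^3(\Q)$ is $\max|a_i|$, where the $a_i$ are coprime integers. Put
\[
N(B):=|\{a\in\mathbb P^3(\Q): a\text{ is obstructed and has height at most }B\}|.
\]

The obstruction was studied in depth by Colliot-Th\'el\`ene, Kanevsky and Sansuc \cite{CKS}. They gave an algorithm that decides it, and the following criterion \cite[Proposition 2]{CKS}.

\begin{theorema}[Colliot-Th\'el\`ene--Kanevsky--Sansuc]
\label{tCKS}
Let the $a_i$ be cubefree integers. If some prime $p\neq3$ divides exactly one of them, then $a$ is not obstructed.
\end{theorema}

This easily gives $N(B)\ll B^2(\log B)^{O(1)}$. In the other direction, their obstructed family $(1,p^2,pq,q^2)$, with primes $p\equiv2$ and $q\equiv5\bmod9$, gives $N(B)\gg B(\log B)^{-2}$. Bright, Browning and Loughran \cite{BBL} studied local solubility and weak approximation in this family on average. Obstructions have been counted in other families by de la Bret\`eche--Browning \cite{BB} for Ch\^atelet surfaces and by Gvirtz--Loughran--Nakahara \cite{GLN} for diagonal K3 surfaces of degree $2$. Closest to this paper is the asymptotic formula of Santens \cite{San} for diagonal quartic surfaces. For cubic surfaces we know of no earlier determination of the order of magnitude.

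\begin{theorem}
\label{tMain}
For some $c>0$ we have, as $B\to\infty$,
\[
N(B)\sim c\,\frac{B^2}{(\log B)^{2/3}}.
\]
\end{theorem}

The constant is a product of local densities, given in \eqref{eConstant}. The density at $3$ is defined by a condition on finitely many $3$-adic surfaces, which we do not tabulate. Unconditionally, Theorem \ref{tMain} provides $(c+o(1))B^2(\log B)^{-2/3}$ counterexamples to the Hasse principle. Under the conjecture above it counts all of them.

The main difficulty is that $\Br X_a/\Br\Q$ has no generator given by one formula in the coefficients, as Uematsu \cite{Uem} showed. Accordingly, we do not try to write the obstruction as a product of cubic residue symbols. We use instead that, for generic $a$, an obstruction forces all cubic Hilbert symbols between the ratios $a_i/a_j$ to vanish. This yields a Heisenberg extension of degree $27$ of $\Q(\sqrt{-3})$, and from it a generator that is uniform along a pencil of surfaces. The obstruction becomes a cubic analogue of a R\'edei symbol; compare \cite{AMM}. We count the surfaces on which this symbol is defined, and prove that it is non-zero for two thirds of them.

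The count uses the method of linked variables of Heath-Brown \cite{HB} and Fouvry--Kl\"uners \cite{FK}, as does \cite{San}. For Heisenberg extensions of $\Q$, the local criterion for existence, the removal of extra ramification by a twist and the expansion of the criterion in cubic characters appear in Fouvry--Koymans \cite{FKo}. We use twisted forms of these steps. Cancellation in sums of generalized R\'edei symbols was obtained in another setting by Koymans--Smith \cite{KS}.

\section{The Brauer group}
Throughout, $\omega$ is a primitive cube root of unity and $G_K$ is the absolute Galois group of $K$. For residues, corestriction and the evaluation of Brauer classes we refer to \cite{CTS}.

\subsection{General theory}
For $\{j,k,l\}=\{1,2,3\}$ put
\[
\alpha_j:=\frac{a_ka_l}{a_0a_j}.
\]
Modulo cubes we have $\alpha_k\alpha_l\equiv a_0/a_j$ and $\alpha_k/\alpha_l\equiv a_k/a_l$. Hence the $\alpha_j$ generate the same group modulo cubes as the ratios of the coefficients. We collect three known results.

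\begin{lemma}
\label{lKnown}
Let $X$ be a diagonal cubic surface over a field $K$ of characteristic $0$.
\begin{enumerate}
\item[(i)] If no $\alpha_j$ is a cube in $K$, then $(\Pic\overline X)^{G_K}$ is generated by the hyperplane class.
\item[(ii)] Suppose that some $\alpha_j$ is a cube in $K$. If $X(K)\neq\emptyset$, then $X$ is $K$-rational, so that $\Br X=\Br K$. If $K=\Q$, then $X$ satisfies the Hasse principle.
\item[(iii)] Suppose that $\omega\in K$ and that $X$ is $x^3+y^3+cz^3+dw^3=0$, with $c,d$ independent in $K^*/K^{*3}$. Then $\Br X/\Br K$ has order $3$ and is generated by the cubic symbol
\[
\cB:=\Bigl(\frac dc,\ \frac{x+\omega y}{x+y}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Segre's criterion, see \cite[\S21]{Man}. For (ii) see \cite{Sel} and \cite[\S1]{CKS}. The order in (iii) is \cite[Proposition 1]{CKS}, and the generator is given in \cite{Uem}.
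\end{proof}

In (iii), let $s$ be the automorphism $y\mapsto\omega y$. Since $z^3+(d/c)w^3$ is a norm from $K(\sqrt[3]{d/c})$, we have
\begin{equation}
\label{eShift}
s^*\cB-\cB=\Bigl(\frac dc,\ \frac{x^3+y^3}{(x+\omega y)^3}\Bigr)=\Bigl(\frac dc,\,c\Bigr)=(d,c).
\end{equation}

Now let $a$ be rational. We call $a$ \emph{degenerate} if one of the numbers $\alpha_j$ or $\alpha_k\alpha_l^{\pm1}$ with $k\neq l$ is a cube. Such an $a$ is not obstructed, either by Lemma \ref{lKnown}(ii) or because $X_a$ has an obvious rational point. We call $a$ \emph{generic} if $\alpha_1,\alpha_2,\alpha_3$ are independent modulo cubes.

Let $a$ be generic, $X=X_a$ and $L=\Q(\omega,\sqrt[3]{a_1/a_0})$. Then $X_L$ has the form in (iii), with $c=a_2/a_0$ and $d=a_3/a_0$. By (i), the restriction $H^1(\Q,\Pic\overline X)\to H^1(L,\Pic\overline X)$ has kernel $H^1(\Gal(L/\Q),\Z)=0$. Thus
\begin{equation}
\label{eInject}
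\Br X/\Br\Q\hookrightarrow\Br X_L/\Br L=\langle\cB\rangle\cong\Z/3\Z.
\end{equation}

\subsection{Local conditions}
\begin{lemma}
\label{lConstant}
If $a$ is generic and obstructed, then every element of $\Br X_a$ is constant on $X_a(\Q_p)$ for every $p$.
\end{lemma}

\begin{proof}
Let $A$ generate $\Br X_a/\Br\Q$. Its local invariants at $p$ lie in one coset of $\frac13\Z/\Z$, and their sum over all places lies in $\frac13\Z/\Z$. So $A$ cannot take three values at $p$.

Suppose that it takes two values $u\neq v$. The zero-cycles cut out by $\Q_p$-lines not contained in $X_a$ are rationally equivalent, so $A$ has the same value $b$ on all of them. The non-empty level sets of $A$ are open, hence Zariski dense. Joining general points of these sets and taking the third point of intersection, we obtain the three distinct values $b-2u$, $b-u-v$ and $b-2v$. This is a contradiction.
\end{proof}

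A prime $p\neq3$ is called \emph{good} if the four numbers $\ord_p(a_i)$ are congruent modulo $3$, \emph{conical} if exactly three of them are, and \emph{planar} otherwise. The number of $j$ with $3\nmid\ord_p(\alpha_j)$ is $0$ in the first case, $3$ in the second, and $1$ or $2$ in the third. By Theorem \ref{tCKS}, an obstructed $a$ has no conical prime.

For the prime $3$, consider the following property of a generic $a$:
\begin{equation}
\label{eThree}
X_a(\Q_3)\neq\emptyset,\text{ and every element of }\Br X_a\text{ is constant on }X_a(\Q_3).
\end{equation}
It depends only on the classes of the $\alpha_j$ in $\Q_3^*/\Q_3^{*3}$. Indeed, a choice of cube roots of the $a_i/a_0$ identifies $\overline X_a$ with the Fermat surface. Then $G_\Q$ acts on the Picard group $P$ of that surface through a surjection onto $\Delta=\mu_3^3\rtimes\Gal(\Q(\omega)/\Q)$, and $\Br X_a/\Br\Q=H^1(\Delta,P)$. The image of this group in $H^1(\Q_3,P)$ is determined by the map $G_{\Q_3}\to\Delta$. For two vectors with the same $3$-adic classes we can choose the cube roots so that these maps agree, and the resulting isomorphism between the two surfaces is defined over $\Q_3$.

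Let $\mathcal T\subseteq(\Q_3^*/\Q_3^{*3})^3$ be the set of classes for which \eqref{eThree} holds. It contains $(1,1,1)$ by Lemma \ref{lKnown}(ii).

\begin{definition}
We call $a$ \emph{admissible at $p\neq3$} if $p$ is good, or if $p$ is planar and the $\alpha_j$ generate a cyclic subgroup of $\Q_p^*/\Q_p^{*3}$. We call $a$ \emph{admissible at $3$} if $(\alpha_1,\alpha_2,\alpha_3)\in\mathcal T$, and \emph{admissible} if it is admissible at all primes.
\end{definition}

The cyclicity is automatic if $p\equiv2\bmod3$.

\begin{lemma}
\label{lAdmissible}
A generic obstructed $a$ is admissible. If $a$ is generic and admissible, then $X_a$ has an adelic point, and $\Br X_a$ is constant on $X_a(\Q_p)$ at every planar prime $p$.
\end{lemma}

\begin{proof}
For the first claim, Theorem \ref{tCKS} and Lemma \ref{lConstant} leave only the planar primes $p\equiv1\bmod3$. At a $\Q_p$-point, exactly two of the terms $a_ix_i^3$ have minimal valuation. So after renumbering $a_1/a_0$ is a cube in $\Q_p$, and $L$ embeds in $\Q_p$. As $a$ is obstructed, \eqref{eInject} is an isomorphism, and $\cB$ is constant on $X_a(\Q_p)$ by Lemma \ref{lConstant}. By \eqref{eShift} the Hilbert symbol $(d,c)_p$ vanishes. This symbol is a non-degenerate alternating form on $\Q_p^*/\Q_p^{*3}\cong\F_3^2$, so $c$ and $d$ generate a cyclic group.

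For the second claim, there are points at good primes by the Chevalley--Warning theorem and Hensel's lemma. At an admissible planar prime, every product of the $\alpha_j$ whose valuation is divisible by $3$ is a cube. This applies to some ratio of two coefficients, which gives a point. It also applies to some $\alpha_j$, and Lemma \ref{lKnown}(ii) concludes the proof.
\end{proof}

\subsection{The Heisenberg class}
Let $a$ be generic and admissible. Put
\[
\lambda_1=a_1/a_0,\qquad\lambda_2=a_3/a_2,\qquad t=a_0/a_2.
\]
Let $L_i=\Q(\theta_i)$ with $\theta_i^3=\lambda_i$, and let $\ell_1=x_0+\theta_1x_1$ and $\ell_2=x_2+\theta_2x_3$. The surface is
\begin{equation}
\label{ePencil}
t\,\Nm_{L_1/\Q}(\ell_1)+\Nm_{L_2/\Q}(\ell_2)=0.
\end{equation}
Let $S$ consist of $3$ and of the primes at which $\lambda_1$ or $\lambda_2$ has valuation not divisible by $3$. Consider the group of order $54$
\[
\HH=\left\{\begin{pmatrix}1&x&z\\0&e&y\\0&0&1\end{pmatrix}:x,y,z\in\F_3,\ e=\pm1\right\}.
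\]
Its subgroup $e=1$ is the Heisenberg group, of exponent $3$. We identify the center of $\HH$ with $\F_3$ through $z$. The abelianization of $\HH$ has order $2$. For $\sigma\in G_\Q$ write $\sigma\omega=\omega^{\epsilon(\sigma)}$ and $\sigma\theta_i=\omega^{\kappa_i(\sigma)}\theta_i$.

\begin{lemma}
\label{lHeis}
There is a continuous surjection $r:G_\Q\to\HH$, unramified at the primes outside $S$, with entries $e=\epsilon$, $x=\epsilon\kappa_1$ and $y=\kappa_2$.
\end{lemma}

\begin{proof}
The remaining entry $\phi$ must satisfy
\[
\phi(\sigma\tau)=\phi(\sigma)+\phi(\tau)+\kappa_1(\sigma)\epsilon(\sigma)\kappa_2(\tau).
\]
It exists if $\kappa_1\cup\kappa_2$ vanishes in $H^2(\Q,\F_3)$, and this may be checked over $\Q(\omega)$. There the class is the symbol $(\lambda_1,\lambda_2)$. By admissibility it is locally trivial away from the unique prime above $3$, so it is trivial by reciprocity. The resulting $r$ is surjective, because $\lambda_1,\lambda_2$ are independent modulo cubes and the center consists of commutators.

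For $p\notin S$ the inertia group at $p$ maps to the center, by a tame character invariant under Frobenius. If this character is non-zero, then $p\equiv1\bmod3$, and we remove it by subtracting from $\phi$ a cubic character of conductor $p$.
\end{proof}

We choose $r$ in terms of $(\lambda_1,\lambda_2)$ only. Since $\kappa_i$ vanishes on $G_{L_i}$, the restriction of $\phi$ is a character $\chi_i:G_{L_i}\to\F_3$. The two characters agree on $G_{L_1L_2}$. Furthermore
\begin{equation}
\label{eCor}
\cores_{L_i/\Q}\chi_i=0,
\end{equation}
because this character factors through $\HH$. In the Brauer group of the function field of $X_a$ we define
\[
\cA:=\cores_{L_1/\Q}(\chi_1,\ell_1/x_0)-\cores_{L_2/\Q}(\chi_2,\ell_2/x_0).
\]

\begin{theorem}
\label{tGenerator}
The class $\cA$ lies in $\Br X_a$ and generates $\Br X_a/\Br\Q$.
\end{theorem}

\begin{proof}
The residue along $x_0=0$ vanishes by \eqref{eCor}. The only other divisor to consider is the union of the nine conjugates of the line $\ell_1=\ell_2=0$. It is irreducible, with field of constants $L_1L_2$. Both $\ell_1$ and $\ell_2$ vanish to order one on this line, and their other conjugates do not vanish on it. So the residue is the restriction of $\chi_1-\chi_2$ to $L_1L_2$, which is zero.

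Now restrict to $L=L_1(\omega)$ and put $\ell^{(j)}=x_0+\omega^j\theta_1x_1$. Conjugation in $\HH$ shows that the corresponding conjugate of $\chi_1$ is $\phi-j\kappa_2$ on $G_L$. By the projection formula and \eqref{ePencil},
\[
\cA_L=\sum_{j=0}^2(\phi-j\kappa_2,\ell^{(j)}/x_0)-(\phi,\Nm(\ell_2)/x_0^3)=(\kappa_2,\ell^{(2)}/\ell^{(1)})-(\phi,t).
\]
The first term on the right is $\pm s^*\cB$. The theorem follows from \eqref{eShift} and \eqref{eInject}.
\end{proof}

\subsection{The local invariants}
We view the invariants of $\cA$ in $\F_3$, normalized so that $\inv(\chi,b)=\ord(b)\chi(\Frob)$ for unramified $\chi$.

Let $p\notin S$ and $g=r(\Frob_p)$. We call $p$ \emph{central} if $\lambda_1$ and $\lambda_2$ are both cubes in $\Q_p$. This means that $g$ has $e=-1$ or lies in the center. Equivalently, $g$ is the product of an element of order at most $2$ and an element $z(p)\in\F_3$ of the center. Note that $a$ is admissible at $p\notin S$ exactly when $p$ is central or $3\mid\ord_p(t)$.

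\begin{lemma}
\label{lInvariants}
Let $a$ be generic and admissible. Then $\inv_p\cA$ is constant on $X_a(\Q_p)$ for every $p$. For fixed $\lambda_1,\lambda_2$ its value $i_p$ has the following properties.
\begin{enumerate}
\item[(i)] It depends only on the class of $t$ in $\Q_p^*/\Q_p^{*3}$.
\item[(ii)] If $p\notin S$, then $i_p=-\ord_p(t)z(p)$ when $p$ is central, and $i_p=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in S$ the constancy follows from Lemma \ref{lAdmissible} and \eqref{eThree}. Multiplying $t$ by a cube amounts to rescaling $(x_0,x_1)$, which preserves $\cA$ by \eqref{eCor}. This gives (i).

Let $p\notin S$. By continuity it suffices to take points with $x_0\Nm(\ell_1)\neq0$. By \eqref{eCor} we have $\sum_{\fp\mid p}\chi_i(\Frob_\fp)=0$, where $\fp$ runs over primes of $L_i$. Hence the invariant is $T_1-T_2$, with
\[
T_i=\sum_{\fp\mid p}\ord_\fp(\ell_i)\chi_i(\Frob_\fp).
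\]
Here $\chi_i(\Frob_\fp)$ is the $z$-entry of a conjugate of $g^f$ in $r(G_{L_i})$, where $f$ is the residue degree. If $p$ is central, this equals $fz(p)$. Then $T_i=z(p)\ord_p\Nm(\ell_i)$, and \eqref{ePencil} gives the result.

Otherwise $g$ has order $3$, $p\equiv1\bmod3$, $3\mid\ord_p(t)$, and $p$ is inert in at least one $L_i$. So both norms in \eqref{ePencil} have valuation divisible by $3$. If $p$ is inert in $L_i$, then $T_i=0$ since $g^3=1$. If $p$ splits in $L_i$, the three conjugates of $\ell_i$ satisfy a linear relation with coefficients $1,\omega,\omega^2$, so two of them have the same valuation. All three valuations are then congruent modulo $3$, and again $T_i=0$.
\end{proof}

Put $I(a):=\sum_pi_p\in\F_3$. Lemma \ref{lAdmissible} and Theorem \ref{tGenerator} give the main result of this section.

\begin{theorem}
\label{tAlgebraic}
A generic $a$ is obstructed if and only if it is admissible and $I(a)\neq0$.
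\end{theorem}

\section{Analytic prerequisites}
\subsection{The parametrization}
The signs of the $a_i$ do not affect $X_a$ up to isomorphism. From now on $a$ is a vector of coprime positive integers; it represents $8$ points of $\mathbb P^3(\Q)$. Let $B$ be large and put
\[
\LL:=\log B,\qquad Z:=\exp(\LL^{1/1000}),\qquad Z_1:=\exp(\LL^{9/10}).
\]
Let $\mathcal M$ be the set of vectors $m=(m_0,\dots,m_3)$ of coprime positive integers such that $p^3\mid M:=m_0m_1m_2m_3$ for every prime $p\neq3$ dividing $M$. Its Euler product shows that
\begin{equation}
\label{eM}
\sum_{m\in\mathcal M}M^{-5/14}<\infty.
\end{equation}
A vector without conical primes can be written uniquely as
\begin{equation}
\label{eParam}
a=(m_0u_1u_2u_3,\ m_1u_1v_2v_3,\ m_2v_1u_2v_3,\ m_3v_1v_2u_3),
\end{equation}
where $m\in\mathcal M$ and $n:=u_1v_1u_2v_2u_3v_3$ is squarefree and prime to $3M$. Then
\begin{equation}
\label{eAlpha}
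a_0a_1a_2a_3=Mn^2,\qquad\alpha_j=\frac{m_km_l}{m_0m_j}\Bigl(\frac{v_j}{u_j}\Bigr)^2.
\end{equation}
A relation among the $\alpha_j$ modulo cubes can involve $\alpha_j$ only if $u_jv_j=1$. Therefore degeneracy depends only on $m$ and on the set of $j$ with $u_jv_j=1$. Moreover, if $a$ is neither degenerate nor generic, then $a=m$. By \eqref{eM} there are $O(B^{10/7})$ such vectors of height at most $B$.

\subsection{The leading constant}
Let $h$ be the multiplicative function supported on squarefree integers with
\[
h(3)=0,\qquad h(p)=\tfrac19\ \ (p\equiv1\bmod3),\qquad h(p)=1\ \ (p\equiv2\bmod3).
\]
For $\nu\in\Z_{\geq0}^4$ let $\vartheta_p(\nu)$ be the probability of admissibility at $p$, when $\ord_p(a_i)=\nu_i$ and the unit parts of the $\alpha_j$ are independent and uniform in $\Z_p^*$. For $p\neq3$ it equals $1$, $0$ or $h(p)$ according as $p$ is good, conical or planar. Put
\[
\sigma_p:=\sum_{\min\nu_i=0}\vartheta_p(\nu)\,p^{-(\nu_0+\nu_1+\nu_2+\nu_3)/2}.
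\]
Then $\sigma_3\geq1/27$. For $p\neq3$, sorting $\nu$ modulo $3$ gives
\[
\sigma_p=\frac{1-p^{-2}}{(1-p^{-3/2})^4}\Bigl(1+\frac1{p^2}+\frac1{p^4}+\frac{6h(p)}p\Bigl(1+\frac1{\sqrt p}+\frac1p\Bigr)^2\Bigr).
\]
The constant of Theorem \ref{tMain} is
\begin{equation}
\label{eConstant}
c=\frac{16}3\,\gamma\prod_p\Bigl(1-\frac1p\Bigr)^{10/3}\sigma_p,\qquad\gamma:=\frac{8\,\Gamma(1/9)^3}{\Gamma(1/3)\,\Gamma(5/9)^6}.
\end{equation}
Since $h(p)=\frac59-\frac49(\frac p3)$ for $p\neq3$, the product converges to a positive number when taken in increasing order of $p$. For $m\in\mathcal M$ we also put
\[
w_m:=\prod_{p\mid3M}\vartheta_p(\ord_pm),\qquad
\Pi_m:=\prod_p\Bigl(1-\frac1p\Bigr)^{10/3}\Bigl(1+\mathbf 1_{p\nmid M}\frac{6h(p)}p\Bigr),
\]
and $c_m:=\gamma\,w_m\Pi_mM^{-1/2}$. Comparing Euler factors, we find $c=\frac{16}3\sum_mc_m$.

\subsection{The two sums}
Let $\mathcal S_m(B,U)$ be the set of admissible vectors \eqref{eParam} of height at most $B$, with the given $m$ and with all $u_j,v_j>U$. For $U\geq1$ these vectors are generic. We will prove three propositions.

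\begin{proposition}
\label{pSmall}
There are $O(B^2\LL^{-7/10})$ non-degenerate admissible vectors of height at most $B$ with $M>\LL^{50}$ or with some $u_j$ or $v_j$ at most $Z$.
\end{proposition}

\begin{proposition}
\label{pCount}
Uniformly for $M\leq\LL^{50}$ we have $|\mathcal S_m(B,Z)|\ll M^{-1/2}B^2\LL^{-2/3}$. For fixed $m$ and $U\in\{Z,Z_1\}$ we have
\[
|\mathcal S_m(B,U)|=(c_m+o(1))B^2\LL^{-2/3}.
\]
\end{proposition}

\begin{proposition}
\label{pTwist}
For fixed $m$ we have
\[
\sum_{a\in\mathcal S_m(B,Z_1)}\omega^{-I(a)}\ll_mB^2\LL^{-2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tMain}]
An obstructed vector is non-degenerate and has no conical prime, so all but $O(B^{10/7})$ of them are generic. By Theorem \ref{tAlgebraic} and Proposition \ref{pSmall},
\[
N(B)=8\sum_{M\leq\LL^{50}}|\{a\in\mathcal S_m(B,Z):I(a)\neq0\}|+O(B^2\LL^{-7/10}).
\]
The indicator of $I\neq0$ is $(2-\omega^I-\omega^{-I})/3$. By Propositions \ref{pCount} and \ref{pTwist}, the term for a fixed $m$ is $(\frac23c_m+o(1))B^2\LL^{-2/3}$. The uniform bound in Proposition \ref{pCount} and \eqref{eM} allow us to sum over $m$ by dominated convergence.
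\end{proof}

\subsection{Oscillation of cubic characters}
Ideals are now ideals of $\Z[\omega]$ prime to $3$, and $(\frac\cdot\fa)$ is the cubic residue symbol. For an integer $b\neq0$, the map $\fa\mapsto(\frac b\fa)$ is a ray class character modulo $9b$, which is principal only if $b$ is a cube. If $\Nm\fd$ is squarefree, then $(\frac\cdot\fd)$ is a primitive Dirichlet character modulo $\Nm\fd$, and it determines $\fd$. Finally, if $\chi(\fa)=(\frac b\fa)\psi(\Nm\fa)$ with a Dirichlet character $\psi$ of order dividing $3$, then for $\fa$ prime to the modulus
\begin{equation}
\label{eParity}
\chi(\fa)/\chi(\overline\fa)=\Bigl(\frac b\fa\Bigr)^2,\qquad\chi(\fa)\chi(\overline\fa)=\psi(\Nm\fa)^2.
\end{equation}
So $\chi$ is principal only if $b$ is a cube and $\psi$ is principal.

The \emph{size} $|y|$ of a positive integer is the integer itself, and that of an ideal is its norm. We write $y\sim Y$ for $Y\leq|y|<2Y$.

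\begin{lemma}
\label{lBilinear}
Let $y$ run over ideals, and let $y'$ run over either integers or ideals, all of squarefree size prime to $3$. Let $e\in\{1,2\}$ and $e'\in\{0,1,2\}$, and put
\[
K(y,y')=\Bigl(\frac{|y'|}y\Bigr)^e\Bigl(\frac{|y|}{y'}\Bigr)^{e'},
\]
omitting the second factor if $y'$ is an integer. For coefficients bounded by $1$, for $1\leq Y,Y'\leq B$ and for any $W$, we have
\[
\sum_{\substack{y\sim Y,\ y'\sim Y'\\|y||y'|\leq W}}b(y)b'(y')K(y,y')\ll YY'\min(Y,Y')^{-1/40}\LL^{O(1)}.
\]
\end{lemma}

\begin{proof}
We use H\"older's inequality as in \cite[\S21]{FI}. The condition $|y||y'|\leq W$ is removed at the cost of a factor $O(\LL)$ by the usual separation of variables \cite[Lemma 13.11]{IK}. Let $T$ be the resulting sum, and suppose that $Y\leq Y'$.

The function $K(y,\cdot)$ is a character modulo $9|y|$. By \eqref{eParity} and the remarks before it, $K(y_1,\cdot)\overline{K(y_2,\cdot)}$ is non-principal unless $|y_1|=|y_2|$, which holds for $O(Y^{3/2})$ pairs. A non-principal character modulo an integer $q$ has partial sums $O(q^2X^{1/2})$ up to $X$, by counting lattice points in residue classes. Put $X=(2Y')^{10}$. H\"older's inequality and multiplicativity give, for some $\xi_y$ with $|\xi_y|=1$,
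\[
|T|^{10}\ll Y^9\sum_{|k|\leq X}\tau_{10}(k)\Bigl|\sum_{y\sim Y}\xi_yK(y,k)\Bigr|.
\]
By Cauchy's inequality this is
\[
\ll Y^9(X\LL^{99})^{1/2}(Y^{3/2}X+Y^6X^{1/2})^{1/2}\ll(YY')^{10}Y^{-1/4}\LL^{50}.
\]
The properties of $K$ that we used also hold with the variables interchanged, which settles the case $Y'\leq Y$.
\end{proof}

\begin{lemma}
\label{lSW}
Fix $A>0$. Let $y$ run over integers or over ideals, and let $\chi$ be respectively a Dirichlet character or a ray class character, of order exactly $3$, modulo an integer $q$. If $q\leq(\log x)^A$ and $\log R\leq(\log x)^A$, then
\[
\sum_{|y|\leq x,\ (|y|,R)=1}h(|y|)\chi(y)\ll_Ax(\log x)^{-A}.
\]
\end{lemma}

\begin{proof}
The Dirichlet series is $L(s,\chi)^{5/9}L(s,\chi(\frac\cdot3))^{-4/9}E(s)$ for integers and $L(s,\chi)^{1/9}E(s)$ for ideals. Here $E$ is holomorphic for $\Re s\geq3/4$, and is $\ll\exp(O(\sum_{p\mid R}p^{-\Re s}))$. The characters are not real, so there is no exceptional zero. Hence, for a small $c_0>0$, the series is holomorphic and $\ll(\log x)^{O_A(1)}$ in the region
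\[
\Re s\geq1-c_0/\sqrt{\log x},\qquad|\Im s|\leq\exp(\sqrt{\log x}),
\]
see \cite[Chapter 5]{IK}. Perron's formula bounds the sum by $O_A(x\exp(-c_1\sqrt{\log x}))$ for some $c_1>0$.
\end{proof}

\section{Study of the main sum}
This section contains the proofs of Propositions \ref{pSmall} and \ref{pCount}.

\subsection{Sums without characters}
The Selberg--Delange method \cite[II.5]{Ten} gives
\begin{equation}
\label{eSD}
\sum_{d\leq x}h(d)\sim\frac{x(\log x)^{-4/9}}{\Gamma(5/9)}\prod_p\Bigl(1-\frac1p\Bigr)^{5/9}\Bigl(1+\frac{h(p)}p\Bigr).
\end{equation}

\begin{lemma}
\label{lUpper}
Let $\emptyset\neq J\subseteq\{1,2,3\}$, let $B^{99/100}\leq B_i\leq B$, and put $D=(B_0B_1B_2B_3)^{1/2}$. The sum of $\prod_jh(u_j)h(v_j)$ over
\[
u_1u_2u_3\leq B_0,\quad u_1v_2v_3\leq B_1,\quad v_1u_2v_3\leq B_2,\quad v_1v_2u_3\leq B_3,
\]
with $u_j=v_j=1$ for $j\notin J$, is $O(D\LL^{|J|/9-1})$.

If $|J|=3$, $0<\varepsilon<1/2$ and $B$ is large in terms of $\varepsilon$, then the terms with $\prod_ju_jv_j\leq\varepsilon D$ or with some variable at most $B^\varepsilon$ contribute $O(\varepsilon^{1/18}D\LL^{-2/3})$.
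\end{lemma}

\begin{proof}
For $j\in J$ let $k_j=1+\lfloor\log u_j\rfloor$ and $l_j=1+\lfloor\log v_j\rfloor$. Let $\eta_i\geq-3$ be $\log B_i$ minus the sum of those $k_j,l_j$ that belong to the $i$-th inequality. By \eqref{eSD}, the terms with given $(k_j,l_j)_j$ contribute
\[
\ll D\exp\Bigl(-\frac12\sum_i\eta_i\Bigr)\prod_{j\in J}(k_jl_j)^{-4/9}.
\]
So we may assume that $\sum\eta_i\leq\LL^{1/2}$. The vector $\eta$ determines all differences $k_j-l_j$. It also determines $\sum k_j$ and $\sum l_j$, and both sums are $\asymp\LL$. For a given $K\asymp\LL$ we have
\[
\sum_{\sum k_j=K}\ \prod_{j\in J}k_j^{-8/9}\ll\LL^{|J|/9-1}.
\]
If $|J|=3$, restricting one $k_j$ to be at most $2\varepsilon\LL$ gains a factor $\varepsilon^{1/9}$ here. Apply Cauchy's inequality for fixed $\eta$, and then sum over $\eta$, which lies in a translate of $\Z^4$. This proves both claims, since $\prod u_jv_j\leq\varepsilon D$ forces $\frac12\sum\eta_i\geq\log(1/\varepsilon)-6$.
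\end{proof}

Let $T_m(B,U)$ be the sum of $h(n)$ over all vectors \eqref{eParam} of height at most $B$, with the given $m$ and with all $u_j,v_j>U$.

\begin{lemma}
\label{lModel}
For fixed $m$ and $U\in\{Z,Z_1\}$ we have
\[
T_m(B,U)\sim\gamma\,\Pi_mM^{-1/2}B^2\LL^{-2/3}.
\]
\end{lemma}

\begin{proof}
By comparing Euler factors, the function $h(d_1\cdots d_6)\mathbf 1_{(d_1\cdots d_6,M)=1}$ is the convolution of $h(d_1)\cdots h(d_6)$ with a function $g$ satisfying $\sum|g(d)|(d_1\cdots d_6)^{-3/4}<\infty$. By \eqref{eSD}, its sum over $d_i\leq x_i$ is asymptotic to
\[
\Gamma(5/9)^{-6}\,\Pi_m\prod_{i=1}^6x_i(\log x_i)^{-4/9},
\]
uniformly for $B^{\varepsilon/2}\leq x_i\leq B^2$.

Remove the terms described in the second part of Lemma \ref{lUpper}, with $B_i=B/m_i$. Approximate the remaining region from inside and outside by boxes with sides $(x_i,(1+\delta)x_i]$. Letting $B\to\infty$ and then $\delta\to0$, we may replace the sum over this region by the integral of $\Gamma(5/9)^{-6}\Pi_m\prod(\log x_i)^{-4/9}$.

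Change variables from the six logarithms to $\log u_1$, $\log u_2$ and $\eta_i=\log(B/a_i)$ for $0\leq i\leq3$. This linear change has determinant $\pm2$. We have $n=B^2M^{-1/2}\exp(-\frac12\sum\eta_i)$, and on our region $\log v_j=\log u_j+O(1)$ and $\sum\log u_j=\LL+O(1)$. So the integral of $\prod(\log x_i)^{-4/9}$, divided by $M^{-1/2}B^2\LL^{-2/3}$, tends as $B\to\infty$ and then $\varepsilon\to0$ to
\[
\frac12\Bigl(\int_0^\infty e^{-\eta/2}\,d\eta\Bigr)^4\iint_{\substack{t_1+t_2+t_3=1\\t_j>0}}(t_1t_2t_3)^{-8/9}\,dt_1\,dt_2=\frac{8\,\Gamma(1/9)^3}{\Gamma(1/3)}.\qedhere
\]
\end{proof}

\subsection{Expanding the local conditions}
Let $M\leq\LL^{50}$, $U\geq Z$ and $\emptyset\neq J\subseteq\{1,2,3\}$. Let $\psi=(\psi_1,\psi_2,\psi_3)$ consist of characters modulo $9M$ of order dividing $3$. Define
\[
\Sigma(J,U,\psi):=\sum_a\prod_{j=1}^3\psi_j(u_j)\overline{\psi_j(v_j)}.
\]
The sum is over the non-degenerate vectors \eqref{eParam} of height at most $B$, with the given $m$, that are admissible at all $p\mid n$ and satisfy
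\[
u_j,v_j>U\quad(j\in J),\qquad u_j,v_j\leq Z^2\quad(j\notin J).
\]

Admissibility at $p\mid u_jv_j$ means that $\alpha_k$ and $\alpha_l$ are cubes modulo $p$. Put $\Lambda_j=\{\alpha_k,\alpha_l,\alpha_k\alpha_l,\alpha_k\alpha_l^2\}$, viewed as a set of four monomials. For $p\equiv1\bmod3$ the indicator of this condition is
\[
\frac19\Bigl(1+\sum_{\beta\in\Lambda_j}\sum_{\fp\mid p}\Bigl(\frac\beta\fp\Bigr)\Bigr),
\]
and for $p\equiv2\bmod3$ it is $1$. Hence, for $w\in\{u_j,v_j\}$, the indicator of admissibility at all $p\mid w$ is
\begin{equation}
\label{eExpand}
h(w)\sum_{w=d\prod_{\beta\in\Lambda_j}\Nm\fd_\beta}\ \prod_{\beta\in\Lambda_j}\Bigl(\frac\beta{\fd_\beta}\Bigr).
\end{equation}
This turns $\Sigma(J,U,\psi)$ into a sum over $6$ integer variables and $24$ ideal variables. The variables arising from $u_j$ or $v_j$ have \emph{index} $j$. Two variables are \emph{linked} if one of them is an ideal $\fd_\beta$ and the other has an index $k$ such that $\alpha_k$ occurs in $\beta$.

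Split the sum into $O(\LL^{30})$ boxes $y\sim Y_y$, with each $Y_y$ a power of $2$. A non-empty box has $\prod Y_y\leq B^2$, and all terms are bounded by $1$. Call a box \emph{negligible} if it contributes $O(B^2\LL^{-400})$, and call $y$ \emph{long} if $Y_y\geq Z^{1/6}$.

\begin{lemma}
\label{lBoxes}
Every box with a long ideal variable is negligible. If $|J|=3$, then a box is negligible unless all $\psi_j$ are principal and all ideal variables are trivial.
\end{lemma}

\begin{proof}
Suppose first that two linked variables $y,y'$ have $Y_y,Y_{y'}\geq\LL^{A_0}$, and fix all the others. Degeneracy is then independent of $y$ and $y'$. By \eqref{eAlpha}, the only factors that involve both variables are a kernel $K(y,y')$ as in Lemma \ref{lBilinear} and one condition $|y||y'|\leq W$ coming from the height. The kernel also enforces the coprimality of $|y|$ and $|y'|$. So the box is negligible for a large absolute constant $A_0$.

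Assume from now on that there is no such pair. Let $y$ be long, and fix all other variables. Those linked to $y$ have size less than $2\LL^{A_0}$. The sum over $y$ is then a bounded multiple of a sum of $h(|y|)\chi(y)$, where $|y|$ runs over an interval and is coprime to some $R\leq B^3$. Here $\chi$ has order dividing $3$ and modulus $\LL^{O(1)}$. By Lemma \ref{lSW}, the box is negligible if $\chi$ is always non-principal.

If $y=\fd_\beta$, then $\chi$ is the product of $(\frac\beta\cdot)$ and a Dirichlet character of the norm. Since $a$ is non-degenerate, $\beta$ is not a cube, so $\chi$ is non-principal by \eqref{eParity}. This proves the first claim.

Now let $|J|=3$, and suppose that no ideal variable is long. The integer variable $d$ of $u_j$ is then at least $Z^{1/3}/16$, so it is long. Its character is the product of $\psi_j$ and of the characters $(\frac\cdot\fd)^{\pm1}$, for the ideal variables $\fd$ linked to $d$. Their moduli are pairwise coprime. So the product is principal only if $\psi_j$ is principal and all these $\fd$ are trivial. Every ideal variable occurs here for some $j$, and whether it is trivial depends only on the box. The second claim follows.
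\end{proof}

\subsection{Proof of Proposition \ref{pCount}}
By \eqref{eAlpha}, admissibility at the primes dividing $3M$ depends only on the classes of the three numbers $u_j/v_j$ in $(\Z/9M\Z)^*$ modulo cubes. Its indicator has mean $w_m$, by the Chinese remainder theorem. Expand it in the $O(\LL^{150})$ triples $\psi$; the coefficients are bounded by $1$. Lemma \ref{lBoxes} gives
\[
|\mathcal S_m(B,U)|=w_mT_m(B,U)+O(B^2\LL^{-100}),
\]
uniformly for $M\leq\LL^{50}$ and $U\geq Z$. Lemmas \ref{lUpper} and \ref{lModel} complete the proof.\qed

\subsection{Proof of Proposition \ref{pSmall}}
For a given $m$ and $Y\leq B^2$, the number of vectors with $a_0a_1a_2a_3\leq Y^2$ is at most
\[
\sum_{n\leq YM^{-1/2}}\tau_6(n)\ll YM^{-1/2}\LL^5.
\]
By \eqref{eM}, the vectors with $M>\LL^{50}$ or $\min a_i\leq B\LL^{-14}$ therefore number $O(B^2\LL^{-2})$.

For the others, \eqref{eAlpha} gives $\LL^{-39}\leq u_j/v_j\leq\LL^{39}$. Let $J$ be the set of $j$ with $u_j,v_j>Z$. Then $u_j,v_j\leq Z^2$ for $j\notin J$. In particular $J\neq\emptyset$, while $|J|\leq2$ by assumption. Dropping the conditions at the primes dividing $3M$, it suffices to bound $\Sigma(J,Z,\psi)$ for principal $\psi$.

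By Lemma \ref{lBoxes} we may restrict to boxes without a long ideal variable. There every variable has size at most $Z^2$, except for the $2|J|$ integer variables with index in $J$. Fix the former variables, and let $k$ be the product of their sizes. Taking absolute values in \eqref{eExpand}, Lemma \ref{lUpper} bounds the remaining sum by $O(k^{-1}M^{-1/2}B^2\LL^{-7/9})$. The sum of $k^{-1}$ over the fixed variables is $O((\log Z)^{30})=O(\LL^{3/100})$. Since $-7/9+3/100<-7/10$, summing over $m$ with \eqref{eM} finishes the proof.\qed

\section{Study of the twisted sum}
\subsection{A large sieve for Heisenberg representations}
Let $\rho_0$ be the representation of $\HH$ induced from the character $\omega^z$ of the subgroup $x=0$. It is irreducible of dimension $3$. Its trace is $3\omega^z$ on the center and $0$ on the rest of the Heisenberg group. On the product of an involution and a central element $z$ the trace is $\omega^z$.

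Put $b_p=1/3$ for $p\equiv1\bmod3$ and $b_p=1$ otherwise. For $r$ as in Lemma \ref{lHeis}, $\rho=\rho_0\circ r$ and $p\notin S$, we obtain
\begin{equation}
\label{eTrace}
b_p\tr\rho(\Frob_p)=\begin{cases}\omega^{z(p)}&\text{if $p$ is central,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\mathcal R$ be the set of isomorphism classes of representations $\rho_0\circ r$, where $r:G_\Q\to\HH$ is any surjection whose ramified primes have product at most $B^3$. This set is finite. For $\rho\in\mathcal R$ let $f_\rho$ be the completely multiplicative function with $f_\rho(p)=\tr\rho(\Frob_p)$ at unramified primes $p>100$, and $f_\rho(p)=0$ at the other primes. Put $P:=\exp(\LL^{2/3})$. We call $\rho$ \emph{exceptional} if
\[
\Bigl|\sum_{p\leq x}b_pf_\rho(p)\Bigr|>x\LL^{-30}\quad\text{for some }x\in[P,B].
\]

\begin{lemma}
\label{lExceptional}
The number of exceptional $\rho$ is $O(\exp(\LL^{1/2}))$.
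\end{lemma}

\begin{proof}
We argue in the manner of Duke--Kowalski \cite{DK}. Let $\rho\neq\rho'$ lie in $\mathcal R$. The representation $\rho\otimes\overline{\rho'}$ has no invariants and factors through a subgroup of $\HH\times\HH$. Such a group is supersolvable, hence monomial. Thus $L(s,\rho\otimes\overline{\rho'})$ is a product of entire Hecke $L$-functions, of total degree $9$ and conductor $B^{O(1)}$.

The series $\sum f_\rho(n)\overline{f_{\rho'}(n)}n^{-s}$ is this $L$-function times an Euler product that is holomorphic and $B^{O(1)}$ for $\Re s\geq3/4$. Mellin inversion and the convexity bound give, for an absolute constant $C$,
\begin{equation}
\label{eOff}
\sum_nf_\rho(n)\overline{f_{\rho'}(n)}e^{-n/X}\ll B^CX^{3/4}.
\end{equation}
For $\rho=\rho'$ the same sum is $O(X(\log X)^8)$, because $|f_\rho(p)|^2\leq9$.

Choose $O(\LL^{32})$ points in $[P,B]$, starting at $P$, with consecutive ratios $1+\LL^{-31}$. For an exceptional $\rho$, the sum over primes exceeds $x\LL^{-31}$ in absolute value at one of these points $x$. Fix such an $x$, and let $\mathcal E$ be the set of $\rho$ with this property at $x$. Put
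\[
k=\lceil(4C+4)\LL/\log x\rceil\ll\LL^{1/3},\qquad X=x^k,
\]
so that $B^{4C+4}\leq X\leq B^{4C+5}$. The $k$-th power of the sum over primes is $\sum_{n\leq X}b(n)f_\rho(n)$, where $b(n)$ does not depend on $\rho$ and $\sum|b(n)|^2\leq k!\,X$. We sum the absolute values over $\rho\in\mathcal E$, and apply Cauchy's inequality in $n$ together with \eqref{eOff}. This gives
\[
|\mathcal E|^2X^2\LL^{-62k}\ll k!\,X\bigl(|\mathcal E|X\LL^8+|\mathcal E|^2XB^{-1}\bigr).
\]
Now $k!\,\LL^{62k}=\exp(O(\LL^{1/3}\log\LL))$, so the last term can be absorbed on the left. Hence $|\mathcal E|\ll\exp(\LL^{2/5})$, and summing over the points $x$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{pTwist}}
Implied constants may now depend on $m$. By \eqref{eParam},
\[
\lambda_1=\frac{m_1v_2v_3}{m_0u_2u_3},\qquad\lambda_2=\frac{m_3v_2u_3}{m_2u_2v_3},\qquad t=\frac{m_0u_1u_3}{m_2v_1v_3}.
\]
So $S$, $r$ and $\rho=\rho_0\circ r$ do not depend on $u_1$ and $v_1$. Put $n'=u_2v_2u_3v_3$, and let $\Psi$ be the group of Dirichlet characters of order dividing $3$ that are unramified outside $S$. Then $|\Psi|\leq3^{|S|}$. For $\psi\in\Psi$ we have $\rho\otimes\psi\in\mathcal R$, since twisting $\rho$ amounts to adding a character to $\phi$.

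We discard three sets of vectors, each of size $O(B^2\LL^{-2})$.

First, we discard those for which $n'$ has more than $20\log\LL$ prime factors. Their number is at most
\[
2^{-20\log\LL}\sum_{n\leq B^2}\tau_{12}(n)\ll B^2\LL^{11-20\log2}.
\]
For the remaining vectors $|\Psi|\ll\LL^{22}$.

Second, we discard those for which $\rho\otimes\psi$ is exceptional for some $\psi\in\Psi$. This representation determines $n'$, as the product of its ramified primes not dividing $3M$. A given $n'>Z_1^4$ arises from $O(\tau_4(n')B^2\LL/n')=O(B^2/Z_1)$ vectors, so Lemma \ref{lExceptional} suffices.

Third, we discard those for which $u_1$ has no prime factor larger than $P$. For $x\geq Z_1$ there are $O(x\exp(-\LL^{1/5}))$ such integers up to $x$, by \cite[III.5, Theorem 1]{Ten}. Summing over the other five variables gives $O(B^2\LL^5\exp(-\LL^{1/5}))$ vectors.

For the remaining vectors write $u_1=pu'$, where $p$ is the largest prime factor of $u_1$. Fix values of $u',v_1,u_2,v_2,u_3,v_3$ that occur. Apart from admissibility, the conditions on $p$ say that $p\nmid3Mv_1n'$ and that $p$ lies in an interval $(x',x]$ with
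\[
P\leq x'\leq x\leq\min\bigl(B,\ B^2/(u'v_1n')\bigr).
\]
Let $F(p)$ be $\omega^{-I(a)}$ if $a$ is admissible, and $0$ otherwise. We have $t=pt'$ with $t'$ fixed, and Lemma \ref{lInvariants} describes the contribution of each prime $q$ to $F(p)$.
\begin{itemize}
\item For $q\notin S$ with $q\neq p$, neither admissibility at $q$ nor $i_q$ depends on $p$.
\item For $q\in S$, both depend only on the class of $p$ in $\Z_q^*/\Z_q^{*3}$.
\item For $q=p$ we have $\ord_p(t)=1$, and the contribution is \eqref{eTrace}.
\end{itemize}
The group $\Psi$ is dual to $\prod_{q\in S}\Z_q^*/\Z_q^{*3}$. By Fourier inversion there are coefficients $\xi_\psi$, independent of $p$ and bounded by $1$, such that
\[
F(p)=\sum_{\psi\in\Psi}\xi_\psi\,b_pf_{\rho\otimes\psi}(p).
\]
None of these representations is exceptional, and only $O(\LL)$ primes divide $3Mv_1n'$. Hence
\[
\sum_pF(p)\ll\LL^{22}(x\LL^{-30}+\LL)\ll\frac{B^2\LL^{-8}}{u'v_1n'}.
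\]
Summing over the six fixed variables gives $O(B^2\LL^{-2})$. This proves Proposition \ref{pTwist}, and with it Theorem \ref{tMain}.\qed

\end{document}
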